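\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,esint,enumitem}

\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newtheorem{mycorollary}[mytheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}

\title[Calder\'on--Zygmund inequalities under a lower Ricci bound]
{The $L^p$-Calder\'on--Zygmund inequality for the complex Hessian and for
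one-forms on non-collapsed manifolds with a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a complete, non-collapsed K\"ahler manifold with Ricci
curvature bounded from below, the complex Hessian satisfies
\[
\|\partial\bar\partial\varphi\|_{L^p}\le C(\|\varphi\|_{L^p}+\|\Delta\varphi\|_{L^p}),
\qquad\forall\,\varphi\in C_c^\infty(M),
\]
for every $1<p<\infty$. For the full Hessian this is known to be false for
every $p>2$. The result is a special case of a Riemannian theorem: under the
same bounds on Ricci curvature and volume, the local Hodge projection onto exact
two-forms and the local Riesz transform on one-forms are bounded on $L^p$ for all
$2\le p<\infty$. No control of the Weitzenb\"ock curvature on two-forms is
needed. The proof rests on an almost sharp Poincar\'e inequality for one-forms
with respect to the heat kernel measure. As a consequence, the full
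Calder\'on--Zygmund inequality holds for all $1<p<\infty$ on non-collapsed
hyperk\"ahler manifolds of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete, connected Riemannian manifold of dimension $n\ge2$,
and let $\Delta=\Div\nabla$. For $1<p<\infty$, the
\textsl{$L^p$-Calder\'on--Zygmund inequality} is the estimate
\begin{equation}\tag{CZ(p)}
\|\Hess\varphi\|_{L^p}\le C(\|\varphi\|_{L^p}+\|\Delta\varphi\|_{L^p}),
\qquad\forall\,\varphi\in C_c^\infty(M).
\end{equation}
It holds in $\R^n$ and on closed manifolds. On non-compact manifolds its validity
depends on the geometry, as B.~G\"uneysu and S.~Pigola showed in \cite{GP}. For
small exponents a lower Ricci bound is enough.

\begin{theorem}[\cite{GP} for $p=2$, \cite{CCT} for $p<2$]
If the Ricci curvature of $M$ is bounded from below, then $CZ(p)$ holds for
$1<p\le2$.
\end{theorem}

The positive results for $p>2$ need more. One can add a positive lower bound on
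the injectivity radius \cite{GP,MMPV,HZ}, or control the whole curvature tensor
\cite{CCT,HW}. G\"uneysu had conjectured in \cite{G} that $\Ric\ge0$ suffices for
all $p$. This was disproved by L.~Marini and G.~Veronelli \cite{MV}, who built on
work of G.~De~Philippis and J.~N\'u\~nez-Zimbr\'on \cite{DPNZ} to obtain
counterexamples of positive sectional curvature for $p>n$. Counterexamples for
every $p>2$ followed in \cite{HMRV}. These manifolds approach singular spaces at
infinity, and a lower Ricci bound cannot prevent this. One is left with the
following problem.

\begin{question}\label{q:main}
Which part of the Calder\'on--Zygmund theory survives for $p>2$ under a lower
Ricci bound, when singularities are allowed to form?
\end{question}

We consider manifolds which satisfy, for some $K\ge0$ and $v>0$,
\begin{equation}\label{H}\tag{H}
\Ric\ge-K^2,\qquad \vol B_r(x)\ge v\,r^n\quad\text{whenever $x\in M$, $r>0$ and $Kr\le1$.}
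\end{equation}
For $K>0$ this is the usual non-collapsing condition. For $K=0$ it means
non-negative Ricci curvature and Euclidean volume growth. On a K\"ahler manifold
we write $d^c\varphi=-d\varphi\circ J$, so that $dd^c=2i\partial\bar\partial$.
Our first result says that for the complex Hessian the whole theory survives.

\begin{mytheorem}\label{t:kahler}
Let $M$ be a complete K\"ahler manifold of real dimension $n$ satisfying
\eqref{H}. For every $1<p<\infty$ there is $C=C(n,p,v)$ such that
\[
\|dd^c\varphi\|_{L^p}\le C\left(\|\Delta\varphi\|_{L^p}+K^2\|\varphi\|_{L^p}\right),
\qquad\forall\,\varphi\in C_c^\infty(M).
\]
\end{mytheorem}

For $p>2$ one cannot replace $dd^c$ with $\Hess$. Indeed, the surfaces
constructed in \cite{MV} are K\"ahler, and they are non-collapsed by \cite{CK}.
Nor can one remove the dependence on $v$; see Remark~\ref{r:v}.

Theorem~\ref{t:kahler} follows from a purely Riemannian statement. We denote by
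$\Box=dd^*+d^*d$ the Hodge Laplacian.

\begin{mytheorem}\label{t:forms}
Let $M$ be a complete Riemannian manifold satisfying \eqref{H}. For all smooth,
compactly supported two-forms $\alpha$ and one-forms $\beta$,
\begin{align}
\|d(\Box+2K^2)^{-1}d^*\alpha\|_{L^p}&\le C\|\alpha\|_{L^p},&&1<p<\infty,\label{e:proj}\\
\|d(\Box+2K^2)^{-1/2}\beta\|_{L^p}&\le C\|\beta\|_{L^p},&&2\le p<\infty,\label{e:riesz}
\end{align}
where $C=C(n,p,v)$.
\end{mytheorem}

When $K=0$ the operators are understood as strong $L^2$ limits for $K\to0$. They
are then the Hodge projection onto the closure of the exact two-forms, and the
Riesz transform $d\,\Box^{-1/2}$.

The Riesz transform theorem of D.~Bakry \cite{Ba}, see also \cite{Li}, gives
estimates of this kind when the Weitzenb\"ock curvature is bounded from below
both on one-forms and on two-forms. The second condition involves the Weyl tensor
and does not follow from \eqref{H}. It is known to be superfluous for the Riesz
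transform when $p\le2$ \cite{Si,CTW1}. For $p>2$, the recent results on the
covariant Riesz transform \cite{CTW2,HW} assume bounds on the whole curvature
tensor.

Both theorems come from an interior estimate, which plays for $d\theta$ the role
that the Cheng--Yau estimate plays for the gradient of a function. We write
$\|T\|_{p,B}=(\fint_B|T|^p)^{1/p}$.

\begin{mytheorem}\label{t:interior}
Let $M$ be a complete Riemannian manifold satisfying \eqref{H}, let $2<p<\infty$
and let $2Kr\le1$. Then every smooth one-form $\theta$ satisfies
\[
\|d\theta\|_{p,B_r(x)}\le C(n,p,v)\Big(\|d\theta\|_{2,B_{2r}(x)}
+r\sup_{B_{2r}(x)}|d^*d\theta|\Big).
\]
\end{mytheorem}

The closest earlier work is due to S.-K.~Chiu \cite{Ch}. On non-collapsed
manifolds with a \emph{two-sided} Ricci bound, he proved the $L^2$ estimate
$\|d\theta\|_{2,B_r}\le C_\varepsilon r^{-\varepsilon}\|\theta\|_{2,B_1}$ for
harmonic one-forms, and deduced the corresponding estimate for the complex
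Hessian of a harmonic function. His starting point, as in \cite{CH}, is a lemma
of J.~Cheeger and G.~Tian \cite[Lemma 7.27]{CT} on homogeneous harmonic one-forms
on cones. His argument uses that the limit cones are smooth outside a closed set
of codimension four. Under \eqref{H}, instead, the singular set can have
codimension two and be dense.

We therefore do no analysis on limit spaces. We work on $M$ with the heat kernel
measure $\nu_t$, and we show that, for a one-form $Y$ and up to small errors,
\[
\int_0^t\!\!\int|dY|^2\,d\nu_\sigma\,d\sigma\;\le\;
\inf_h\int|Y-dh|^2\,d\nu_t\;\le\;t\int|dY|^2\,d\nu_t .
\]
The first inequality holds when $Y$ is almost harmonic. The second one is the key
point. It holds at every scale at which $M$ is almost conical, and by the entropy
formula this is the case for most scales. Both constants are equal to one, and
this forces the $L^2$ averages of $dY$ to grow more slowly than any power as the
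radius shrinks. To pass from averages to $L^p$ bounds, we show that on almost
Euclidean balls $dY$ is close in $L^2$ to a bounded form. We conclude with a
real-variable argument in the style of Caffarelli--Peral \cite{CP} and Shen
\cite{Sh}, and with the volume estimate for singular sets of Cheeger and Naber
\cite{CN13}.

The method is tied to the degree: Theorem~\ref{t:interior} is false for two-forms
$\theta$, see Remark~\ref{r:degree}. We do not know whether it holds for
$p=\infty$.

\vspace{\baselineskip}

We now list three consequences. On a hyperk\"ahler manifold the three complex
Hessians determine the real one. Hence in this class the answer to
Question~\ref{q:main} is the original inequality, with no assumption on the
injectivity radius or on the sectional curvature.

\begin{mycorollary}\label{c:hk}
Let $M$ be a complete hyperk\"ahler manifold of any dimension satisfying
\eqref{H}. Then, for every $1<p<\infty$,
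\[
\|\Hess\varphi\|_{L^p}\le C(n,p,v)\left(\|\Delta\varphi\|_{L^p}+K^2\|\varphi\|_{L^p}\right),
\qquad\forall\,\varphi\in C_c^\infty(M).
\]
\end{mycorollary}

Next, consider $H^{2,p}(M)=\{u\in L^p:\Delta u\in L^p\}$. It is shown in
\cite{MV} that this space can be strictly larger than $W^{2,p}(M)$. In the
K\"ahler case it can nevertheless be identified with a second order Sobolev
space.

\begin{mycorollary}\label{c:sob}
If $M$ is a complete K\"ahler manifold satisfying \eqref{H} and $1<p<\infty$, then
$H^{2,p}(M)=\{u\in L^p:\ \nabla u\in L^p,\ dd^cu\in L^p\}$.
\end{mycorollary}

Finally, the Liouville theorems proved in \cite{CH} for asymptotically conical
manifolds and in \cite{Ch} for Ricci-flat manifolds hold without either
assumption. Below, $r$ is the distance from a fixed point.

\begin{mycorollary}\label{c:liouville}
Let $M$ be complete, with $\Ric\ge0$ and Euclidean volume growth, and let
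$0\le\gamma<1$. Every one-form $\theta$ with $\Box\theta=0$ and
$|\theta|=O(r^\gamma)$ is exact. If $M$ is K\"ahler, every harmonic function
$u=O(r^{1+\gamma})$ is the real part of a holomorphic function.
\end{mycorollary}

The plan is the following. Section~\ref{s:heat} contains the two inequalities for
the heat kernel measure. In Section~\ref{s:decay} we use them to control the
$L^2$ averages of $d\theta$ on small balls. Section~\ref{s:flat} deals with almost
Euclidean balls and with the real-variable lemma. The results stated above are
proved in Section~\ref{s:proofs}.

\section{One-forms and the heat kernel measure}\label{s:heat}

In Sections~\ref{s:heat}--\ref{s:flat} we assume \eqref{H} with $K=1$. The letters
$C,c$ denote positive constants depending only on $n$ and $v$; subscripts such as
$C_\varepsilon$ indicate further dependence. If $r\le1$, the metric $r^{-2}g$
satisfies the same assumptions, and we call this substitution \emph{rescaling to
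$r=1$}. We identify one-forms and vector fields. Two-forms are normed so that the
$e^i\wedge e^j$, $i<j$, are orthonormal. If $\nabla X=S+A$ is the decomposition
into symmetric and antisymmetric parts, then
\begin{equation}\label{e:norms}
|dX|^2=2|A|^2\le2|\nabla X|^2 .
\end{equation}

We use freely the following classical consequences of \eqref{H}; see
\cite{SC,SY}. One has $cr^n\le\vol B_r(x)$ for $r\le 2$, and
$\vol B_r(x)\le Cr^ne^{Cr}$ for all $r$. On balls of radius at most one, the
Neumann--Poincar\'e inequality, the mean value inequality for subsolutions and
the Cheng--Yau estimate hold with uniform constants. Functions supported in a unit
ball satisfy the Sobolev inequality $\|h\|_{L^s}\le C\|h\|_{W^{1,2}}$, where from
now on
\[
s=\frac{2n}{n-1}>2 .
\]
For each $x$ there is a smooth cut-off function $\chi_x$, supported in
$B_{1/2}(x)$ and equal to $1$ on $B_{1/4}(x)$, with
$|\nabla\chi_x|+|\Delta\chi_x|\le C$ \cite[Theorem 6.33]{CC96}. There is also an
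increasing sequence of cut-off functions $\zeta_k\in C_c^\infty(M)$, eventually
equal to $1$ on each compact set, with $|\nabla\zeta_k|+|\Delta\zeta_k|\le C$.

Let $P_t=e^{t\Delta}$ and let $H_t(x,y)$ be its kernel. For $t\le2$ and
$d=d(x,y)$, the Li--Yau estimates \cite{LY,SC} give
\begin{equation}\label{e:gauss}
\begin{gathered}
c\,t^{-n/2}e^{-d^2/3t}\le H_t(x,y)\le C\,t^{-n/2}e^{-d^2/5t},\\
|\partial_tH_t|+|\nabla H_t|^2/H_t\le C\,t^{-1-n/2}e^{-cd^2/t}.
\end{gathered}
\end{equation}
For $t\le1$ we have the local Poincar\'e inequalities \cite[Theorem 4.7.2]{BGL}
\begin{equation}\label{e:BL}
c\,t\,|dP_th|^2\le P_t(h^2)-(P_th)^2\le C\,t\,P_t|dh|^2 .
\end{equation}
On one-forms, $|e^{-t\Box}Z|\le e^tP_t|Z|$, $e^{-t\Box}dh=dP_th$ and
$d^*e^{-t\Box}Z=P_td^*Z$; see \cite{Ba}.

For $x\in M$ and $0<t\le1$ consider the probability measure
\[
\nu_{x,t}=H_t(x,\cdot)\vol=e^{-f}\vol .
\]
Let $\Ric_-\le 1$ be the negative part of the lowest eigenvalue of $\Ric$, and set
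\[
Q=\Big|\Hess f-\frac g{2t}\Big|+\Ric_-,\qquad
\dd(x,t)=t\,\|Q\|_{L^2(\nu_{x,t})} .
\]
Then $\Ric+\Hess f\ge(\frac1{2t}-Q)g$. The quantity $\dd$ is invariant under
parabolic rescaling, and it measures how far $M$ is from a cone with vertex $x$ at
scale $\sqrt t$. The next lemma is a form of L.~Ni's entropy formula \cite{Ni};
see \cite{CJN} for its use under a lower Ricci bound.

\begin{lemma}\label{l:entropy}
For every $x\in M$ we have $\int_0^1\dd(x,t)^2\,\frac{dt}t\le C$.
\end{lemma}

\begin{proof}
Write $H=H_t(x,\cdot)$, $w=|\nabla f|^2H$ and $\mathcal I(t)=\int_Mw$. By
\eqref{e:gauss},
\begin{equation}\label{e:fisher}
\mathcal I(t)\le\frac Ct,\qquad\Big|\int f\,d\nu_{x,t}-\frac n2\log t\Big|\le C .
\end{equation}
The heat equation and the Bochner formula give $H\Delta f=w-\partial_tH$ and
\[
(\partial_t-\Delta)(fH)=w,\qquad
(\partial_t-\Delta)w=-2H\big(|\Hess f|^2+\Ric(\nabla f,\nabla f)\big).
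\]
In particular $\int\Delta f\,d\nu_{x,t}=\mathcal I(t)$. Integrate the two
displayed identities over $M\times[a,1]$ against $\zeta_k$ and $t\zeta_k$
respectively. The terms containing $\Delta\zeta_k$ tend to zero by
\eqref{e:gauss}, and we obtain
\begin{gather*}
\int_a^1\mathcal I\,dt\ge\frac n2\log\frac1a-C,\\
\int_a^12t\int|\Hess f|^2d\nu_{x,t}\,dt\le a\mathcal I(a)+\int_a^1(1+2t)\mathcal I\,dt .
\end{gather*}
Since $2t|\Hess f-g/2t|^2=2t|\Hess f|^2-2\Delta f+n/2t$, it follows that
\[
\int_a^12t\int\Big|\Hess f-\frac g{2t}\Big|^2d\nu_{x,t}\,dt
\le a\mathcal I(a)+\int_a^1\Big(2t\mathcal I-\mathcal I+\frac n{2t}\Big)dt\le C .
\]
Let $a\to0$ and recall that $\Ric_-\le1$.
\end{proof}

Fix $x\in M$. For a smooth, compactly supported one-form $Y$ we put
\[
N(t)=\inf_{h\in C_c^\infty(M)}\int|Y-dh|^2\,d\nu_{x,t},\qquad
D(t)=\int|dY|^2\,d\nu_{x,t}.
\]
The following inequality is the main step of the paper. It is essential that the
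coefficient of $tD(t)$ is exactly one.

\begin{proposition}\label{p:sharp}
For every $\eta>0$ there is $\delta=\delta(n,v,\eta)>0$ with the following
property. If $t\le1$ and $\dd(x,t)\le\delta$, then for every smooth, compactly
supported one-form $Y$
\[
N(t)\le t\,D(t)+\eta\,\|Y\|_{L^s(\nu_{x,t})}^2 .
\]
\end{proposition}

\begin{proof}
Write $\nu=\nu_{x,t}$, and let $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\nu)$.
We normalize $\|Y\|_{L^s(\nu)}=1$. Then $N(t)\le1$, so we may assume $tD(t)\le1$.
If $h_j$ is a minimizing sequence, then $Y-dh_j$ converges in $L^2(\nu)$ to a form
$X$ orthogonal to $dC_c^\infty(M)$. Thus, in the sense of distributions,
\[
dX=dY,\qquad \Div_fX:=\Div X-\langle\nabla f,X\rangle=0 .
\]
This system is elliptic, so $X$ is smooth. Moreover
$N(t)=\|X\|^2=(X,Y)$ and $\|Y-X\|\le1$.

\emph{Step 1: the region where $X$ is bounded.} We use a nonlinear version of the
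Bochner--Yano formula, so that only the $L^2$ norm of $Q$ appears. Let $L>1$.
Choose a smooth function $\psi$ on $[0,\infty)$ with $\psi(z)=z^2/2$ on $[0,L]$,
$0\le\psi''\le1$, and $\psi''=0$ on $[2L,\infty)$. Then
$0\le\psi'(z)\le\min\{z,2L\}$. Set
\[
W=\frac{\psi'(|X|)}{|X|}\,X .
\]
Regard $\nabla X=S+A$ as the endomorphism $\xi\mapsto\nabla_\xi X$. Then
$\nabla W=T\circ\nabla X$, where $T$ is the Hessian of $\xi\mapsto\psi(|\xi|)$ at
$\xi=X$. The endomorphism $T$ is symmetric, $0\le T\le\mathrm{Id}$, and
$T=\mathrm{Id}$ where $|X|\le L$. Commuting covariant derivatives gives
\[
\Div_f(\nabla_WX)=\tr(\nabla W\circ\nabla X)+(\Ric+\Hess f)(W,X)+W(\Div_fX),
\]
and the last term is zero. Since $SA+AS$ is antisymmetric, its product with $T$
has zero trace. Hence
\[
\tr(\nabla W\circ\nabla X)=\tr(STS)+\tr(ATA)\ge\one_{\{|X|\le L\}}|S|^2-|A|^2 .
\]
Also $(\Ric+\Hess f)(W,X)\ge(\frac1{2t}-Q)\,\psi'(|X|)|X|$. By \eqref{e:norms} we
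get
\[
\one_{\{|X|\le L\}}\Big(|S|^2+\frac{|X|^2}{2t}\Big)
\le\frac12|dY|^2+2LQ|X|+\Div_f(\nabla_WX).
\]
We integrate this against $\zeta_k\,d\nu$. Outside $\supp Y$ we have $A=0$, and so
$\nabla_WX=\nabla(\psi(|X|))$ there. For large $k$, two integrations by parts give
\[
\int\zeta_k\Div_f(\nabla_WX)\,d\nu=\int\psi(|X|)\Div_f(\nabla\zeta_k)\,d\nu .
\]
The last integrand is bounded by $CL|X|(1+|\nabla f|)$, which is in $L^1(\nu)$ by
\eqref{e:fisher}. So the integral tends to zero, and
\begin{equation}\label{e:trunc}
\int_{\{|X|\le L\}}\big(2t|S|^2+|X|^2\big)\,d\nu\le tD(t)+4L\delta .
\end{equation}
We shall take $4L\delta\le1$, so that the right-hand side is at most $2$.

\emph{Step 2: the region where $X$ is large.} Let
$\vartheta=(1-\log_+|X|/\log L)_+$, and write
\[
N(t)=(\vartheta X,X)+(\vartheta X,Y-X)+((1-\vartheta)X,Y).
\]
The first term is at most $tD(t)+4L\delta$ by \eqref{e:trunc}. For the second one,
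observe that almost everywhere
\[
\Div_f(\vartheta X)=\langle\nabla\vartheta,X\rangle
=-\one_{\{1<|X|<L\}}\frac{\langle SX,X\rangle}{|X|^2\log L}.
\]
By \eqref{e:trunc}, this function has norm at most $(\sqrt t\log L)^{-1}$. Its
$\nu$-mean is zero, as one sees by testing with $\zeta_k$, because $\vartheta X$
is bounded. Therefore \eqref{e:BL} gives
\[
(\vartheta X,dh_j)=-\int\big(h_j-P_th_j(x)\big)\Div_f(\vartheta X)\,d\nu
\le\frac{C\|dh_j\|}{\log L},
\]
and in the limit $(\vartheta X,Y-X)\le C/\log L$. For the third term, let $s'<2$
be the conjugate exponent of $s$. Then
\[
(1-\vartheta)|X|\le\frac{|X|\log_+|X|}{\log L}\le\frac{C|X|^{2/s'}}{\log L},
\]
and H\"older's inequality yields $((1-\vartheta)X,Y)\le C/\log L$. Altogether
\[
N(t)\le tD(t)+4L\delta+C/\log L .
\]
It remains to choose first $L$ large and then $\delta$ small.
\end{proof}

The opposite inequality holds at all scales. It is an analogue for one-forms of
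the first inequality in \eqref{e:BL}.

\begin{lemma}\label{l:reverse}
For $t\le1$ and every smooth, compactly supported one-form $Y$,
\[
\Big(\int_0^tD(\sigma)\,d\sigma\Big)^{1/2}
\le e^t\Big(N(t)^{1/2}+\int_0^t\|\Box Y\|_{L^2(\nu_{x,u})}\,du\Big).
\]
\end{lemma}

\begin{proof}
Let $Z$ be a smooth, compactly supported one-form and $Z_\sigma=e^{-\sigma\Box}Z$.
The function $w=e^{-2\sigma}|Z_\sigma|^2$ is bounded. By the Bochner formula and
\eqref{e:norms},
\[
(\partial_\sigma-\Delta)w\le-\zeta_k\,e^{-2\sigma}|dZ_\sigma|^2\qquad\text{for every }k.
\]
Since $M$ is stochastically complete, the maximum principle holds for bounded
subsolutions. Applying it and letting $k\to\infty$, we find for every $u>0$
\begin{equation}\label{e:rev}
\int_0^uP_\sigma\big(|d\,e^{-(u-\sigma)\Box}Z|^2\big)(x)\,d\sigma\le e^{2u}P_u|Z|^2(x).
\end{equation}
Now let $h\in C_c^\infty(M)$. As $e^{-\sigma\Box}dh$ is exact, for $0<\sigma<t$ we
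have
\[
dY=d\,e^{-(t-\sigma)\Box}(Y-dh)+\int_\sigma^td\,e^{-(u-\sigma)\Box}\,\Box Y\,du .
\]
Take the norm of both sides in $L^2(d\nu_{x,\sigma}\,d\sigma)$ over
$M\times(0,t)$. The conclusion follows from Minkowski's inequality and from
\eqref{e:rev}, applied to $Z=Y-dh$ and to $Z=\Box Y$.
\end{proof}

\begin{remark}
For the form $x_1dx_2-x_2dx_1$ on $\R^n$, with base point the origin, one has
$D\equiv4$ and $N(t)=4t$. So the leading constants in both inequalities are the
Euclidean ones.
\end{remark}

\section{Growth of the exterior derivative on small balls}\label{s:decay}

In this section $\theta$ is a smooth one-form on $M$. For $r\le1$ we set
\begin{align*}
E(x,r)&=r^{-1}\inf\big\{\|\theta-dh\|_{2,B_r(x)}:\ h\in C^\infty(B_r(x))\big\},\\
G(x,r)&=\|d\theta\|_{2,B_r(x)}+r\sup_{B_r(x)}|d^*d\theta| .
\end{align*}
These two quantities scale in the same way. By the Neumann--Poincar\'e inequality
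and elliptic regularity, the infimum is attained. The minimizer $X=\theta-dh$
satisfies
\[
d^*X=0,\qquad dX=d\theta,\qquad\Box X=d^*d\theta\qquad\text{on }B_r(x),
\]
and we call it the \emph{Coulomb gauge} of $\theta$ on $B_r(x)$. For $r=1$ we have
\begin{equation}\label{e:coulomb}
\begin{aligned}
\|\nabla X\|_{L^2(B_{3/4}(x))}&\le C\big(E(x,1)+\|d\theta\|_{2,B_1(x)}\big),\\
\sup_{B_{3/4}(x)}|X|&\le C\big(E(x,1)+\sup_{B_1(x)}|d^*d\theta|\big).
\end{aligned}
\end{equation}
The first bound is the integrated Bochner formula for a cut-off of $X$. The second
is the mean value inequality for $w=|X|^2+\sup_{B_1(x)}|d^*d\theta|^2$, which
satisfies $\Delta w\ge-3w$.

Our aim is to show that $G$ grows more slowly than any power as $r\to0$. As a tool
we first need a bound for $E$ in terms of $d\theta$ alone. This is a local version
of the Poincar\'e inequality for one-forms considered by S.~Honda and A.~Mondino
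in \cite{HM}. We derive it from the next two lemmas.

\begin{lemma}\label{l:tail}
For every $a>0$ and $0<\rho\le r\le1$,
\[
E(x,\rho)\le C_a(\rho/r)^aE(x,r)+C_{a,\rho/r}\|d\theta\|_{2,B_r(x)} .
\]
\end{lemma}

\begin{proof}
Let $\tau\in(0,1/4)$ and $\eta\in(0,1)$, and let $\delta$ be given by
Proposition~\ref{p:sharp}. Call a radius $r$ good if $\dd(x,t)\le\delta$ for some
$t\in[\tau^2r^2,2\tau^2r^2]$.

Suppose that $r$ is good and rescale to $r=1$. Write $E=E(x,1)$ and
$F=\|d\theta\|_{2,B_1(x)}$. Let $Y=\chi_xX$, where $X$ is the Coulomb gauge on
$B_1(x)$. By \eqref{e:coulomb} and the Sobolev inequality,
$\|Y\|_{L^s}\le C(E+F)$. By \eqref{e:gauss}, the kernel $H_t(x,\cdot)$ is at least
$c\tau^{-n}$ on $B_\tau(x)$, at most $C\tau^{-n}$ everywhere, and at most
$C\tau^{-n}e^{-c/\tau^2}$ on $\supp\nabla\chi_x$. Hence
Proposition~\ref{p:sharp} gives
\[
\tau^2E(x,\tau)^2\le CN(t)\le C\tau^{-n}\big(F^2+(e^{-c/\tau^2}+\eta)E^2\big).
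\]
Choosing $\tau$ and then $\eta$ small in terms of $a$, we obtain for good $r$
\[
E(x,\tau r)\le\tau^aE(x,r)+C_a\|d\theta\|_{2,B_r(x)} .
\]
By Lemma~\ref{l:entropy}, at most $C/\delta^2$ of the radii $\tau^kr$, $k\ge0$, are
not good. At these radii, and for the last incomplete step, we use the trivial
bound $E(x,\rho)\le C(r/\rho)^{1+n/2}E(x,r)$. The lemma follows by iteration.
\end{proof}

The second lemma combines a covering space argument of M.~Anderson \cite{An} with
a \v Cech patching argument of the kind used in \cite{Mc}.

\begin{lemma}\label{l:cech}
There are $\Lambda_0,C_0\ge1$, depending only on $n$ and $v$, such that
\[
E(x,r)\le C_0\sup_{y\in B_{\Lambda_0r}(x)}E(y,r/2)\qquad\text{whenever }\Lambda_0r\le1 .
\]
\end{lemma}

\begin{proof}
Let $U=B_{\Lambda_0r}(x)$.

\emph{Step 1: if $\Lambda_0$ is large, every closed one-form $\beta$ on $U$ is
exact on $B_r(x)$.} Otherwise $\beta$ has non-zero integral along a loop in
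$B_r(x)$. Cut this loop into short arcs and join their endpoints to $x$. We find a
loop $\gamma$ at $x$, of length at most $3r$, with $\int_\gamma\beta\ne0$.

Let $\tilde x$ be a lift of $x$ to the universal cover of $U$. Geodesics from
$\tilde x$ exist up to length $\Lambda_0r$, so Bishop's inequality gives
$\vol B_{\Lambda_0r/2}(\tilde x)\le C(n)(\Lambda_0r)^n$. On the other hand, every
$y\in B_{\Lambda_0r/4}(x)$ has at least $\Lambda_0/12$ preimages in this ball.
They are obtained by lifting $\gamma^k$, $0\le k\le\Lambda_0/12$, followed by a
minimizing geodesic from $x$ to $y$. They are distinct because the integrals of
$\beta$ along these paths are distinct. Hence $4^{-n}v\Lambda_0/12\le C(n)$, which
is false for large $\Lambda_0$.

\emph{Step 2: patching.} Rescale to $r=1$, call $m$ the supremum in the statement,
and put $\rho=1/20$. Let $\{y_i\}$ be a maximal $\rho$-separated subset of $U$. It
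has at most $C$ elements. Let $\{\phi_i\}$ be a smooth partition of unity on $U$,
subordinate to the sets $U_i=U\cap B_{2\rho}(y_i)$, with $|d\phi_i|\le C$. Choose
$h_i$ with $\|\theta-dh_i\|_{L^2(B_{1/2}(y_i))}\le Cm$.

If $U_i\cap U_j\neq\emptyset$, then $h_i-h_j$ is defined on $B_{3\rho}(y_i)$. The
Poincar\'e inequality gives constants $c_{ij}=-c_{ji}$ with
\[
\|h_i-h_j-c_{ij}\|_{L^2(B_{3\rho}(y_i)\cap B_{3\rho}(y_j))}\le Cm .
\]
If $z\in U_i\cap U_j\cap U_k$, integrating over $B_\rho(z)$ gives
$|c_{ij}+c_{jk}+c_{ki}|\le Cm$. Consider the linear map
$(c_{ij})\mapsto(c_{ij}+c_{jk}+c_{ki})$ on antisymmetric families, where the pairs
and triples run over the non-empty intersections. It is represented by one of
finitely many matrices, whose list depends only on $n$ and $v$. So its kernel
contains an element $(c'_{ij})$ with $|c'_{ij}-c_{ij}|\le Cm$.

On $U_i$ define $k_i=\sum_j\phi_j(h_j+c'_{ij})$. Then $k_i-k_l=c'_{il}$ on
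$U_i\cap U_l$, so the forms $dk_i$ patch to a closed form $\beta$ on $U$. On $U_i$
we have
\[
\beta-\theta=\sum_j\phi_j(dh_j-\theta)-\sum_j(h_i-h_j-c'_{ij})\,d\phi_j .
\]
Thus $\|\beta-\theta\|_{L^2(U)}\le Cm$, and Step 1 concludes the proof.
\end{proof}

From now on $\Lambda=4\Lambda_0$.

\begin{lemma}\label{l:poincare}
If $\Lambda r\le1$, then $E(x,r)\le C\|d\theta\|_{2,B_{\Lambda r}(x)}$.
\end{lemma}

\begin{proof}
Applying Lemma~\ref{l:cech} $k$ times, we get
\[
E(x,r)\le C_0^k\sup_{y\in B_{2\Lambda_0r}(x)}E(y,2^{-k}r).
\]
We use Lemma~\ref{l:tail} between the radii $2^{-k}r$ and $r/2$, with
$2^a=2C_0$. Fixing $k$ so that $2C_0C_a2^{-k}\le2^{-n}$, we obtain
\[
E(x,r)\le2^{-n}\sup_{y\in B_{2\Lambda_0r}(x)}E(y,r/2)
+Cr^{-n/2}\|d\theta\|_{L^2(B_{3\Lambda_0r}(x))}.
\]
Now iterate this inequality $l$ times. All the balls involved lie in
$B=B_{\Lambda r}(x)$, and $E(y,\rho)\le\rho^{-1}\sup_B|\theta|$ for each of them.
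Hence
\[
E(x,r)\le2^{(1-n)l}r^{-1}\sup_B|\theta|
+Cr^{-n/2}\|d\theta\|_{L^2(B)}\sum_{i<l}2^{-ni/2}.
\]
Since $n\ge2$, we conclude by letting $l\to\infty$.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{p:morrey}
For every $\varepsilon>0$ and $0<\rho\le r\le1$,
\[
G(x,\rho)\le C_\varepsilon(r/\rho)^{\varepsilon}G(x,r).
\]
\end{proposition}

\begin{proof}
We may assume $\varepsilon<1/2$, and it is enough to obtain the exponent
$2\varepsilon$. Fix $t_0=t_0(\varepsilon)\in(0,1/16)$ with
$e^{2t_0}(1+\varepsilon)(1-\varepsilon)\le1$. Let $\tau\in(0,\sqrt{t_0})$, to be
chosen later, and let $\delta$ be given by Proposition~\ref{p:sharp} for
$\eta=\tau^2$. In this proof we call a radius $r\le1$ good if
\[
\int_{(\tau r/\Lambda)^2}^{(r/\Lambda)^2}\dd(x,t)^2\,\frac{dt}t\le\delta^2 .
\]

Suppose that $r$ is good. Rescale so that $r/\Lambda=1$, and normalize
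$G(x,\Lambda)=1$. Let $X$ be the Coulomb gauge on $B_1(x)$ and $Y=\chi_xX$. By
Lemma~\ref{l:poincare} and \eqref{e:coulomb} we have $|Y|\le C$. Moreover the form
\[
\Box Y=\chi_x\,d^*d\theta-2\nabla_{\nabla\chi_x}X-(\Delta\chi_x)X
\]
is bounded by $1$ on $B_{1/4}(x)$ and by $C$ in $L^2(M)$. Since
$H_u(x,\cdot)\le C$ outside $B_{1/4}(x)$, we get
$\|\Box Y\|_{L^2(\nu_{x,u})}\le C$ for all $u\le1$.

Set $I(t)=\int_0^tD(\sigma)\,d\sigma$. Lemma~\ref{l:reverse} reads
$I(t)^{1/2}\le e^t(N(t)^{1/2}+Ct)$. Thus $I\le C$, and
$(1-\varepsilon)I(t)\le N(t)+C_\varepsilon t^2$ for $t\le t_0$. Let
$\Sigma=\{t\in[\tau^2,t_0]:\dd(x,t)>\delta\}$. Since $r$ is good,
$\int_\Sigma dt/t\le1$. By Proposition~\ref{p:sharp},
\[
(1-\varepsilon)I(t)\le tI'(t)+C_\varepsilon(\tau^2+t^2),
\qquad t\in[\tau^2,t_0]\setminus\Sigma .
\]
On $\Sigma$ we only use $I'\ge0$. Consider the integrating factor
\[
\mu(t)=\exp\Big((1-\varepsilon)\int_{[t,t_0]\setminus\Sigma}\frac{du}u\Big),
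\qquad e^{-1}(t_0/t)^{1-\varepsilon}\le\mu(t)\le(t_0/t)^{1-\varepsilon}.
\]
Then $(\mu I)'\ge-C_\varepsilon t^{\varepsilon-2}(\tau^2+t^2)$ almost everywhere on
$[\tau^2,t_0]$. Integrating, we find $\mu(\tau^2)I(\tau^2)\le C_\varepsilon$, that
is,
\[
I(\tau^2)\le C_\varepsilon\tau^{2-2\varepsilon}.
\]
By \eqref{e:gauss}, $D(\sigma)\ge c\|d\theta\|_{2,B_\tau(x)}^2$ for
$\sigma\in[\tau^2/2,\tau^2]$. Hence $G(x,\tau)\le C_\varepsilon\tau^{-\varepsilon}$.
This constant does not depend on $\tau$, so we can fix $\tau$ with
$C_\varepsilon\le\tau^{-\varepsilon}$.

Put $\kappa=\tau/\Lambda$. In the original scale we have proved that
\[
G(x,\kappa r)\le\kappa^{-2\varepsilon}G(x,r)\qquad\text{if $r$ is good}.
\]
The intervals of integration attached to the radii $\kappa^kr$, $k\ge0$, are
disjoint. By Lemma~\ref{l:entropy}, at most $C/\delta^2$ of these radii are not
good. At those, and for the last incomplete step, we use
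$G(x,\rho)\le C(r/\rho)^{n/2}G(x,r)$. Iteration completes the proof.
\end{proof}

\section{Almost Euclidean balls and higher integrability}\label{s:flat}

A bound on $L^2$ averages does not by itself improve integrability. The missing
information is found on balls that are close to Euclidean ones.

Let $0<\delta<1$. We say that $B_r(x)$ is \emph{$\delta$-flat} if there are
harmonic functions $b_1,\dots,b_n$ on $B_r(x)$ such that $|\nabla b_i|\le2$ and
\[
\fint_{B_r(x)}\Big(\sum_{i,j}|\langle\nabla b_i,\nabla b_j\rangle-\delta_{ij}|^2
+r^2\sum_i|\Hess b_i|^2\Big)\le\delta^2 .
\]
Let $\rho_\delta(x)$ be the supremum of those $r\in[0,1]$ such that every ball
$B_{r'}(y)$ with $d(x,y)+r'<r$ is $\delta$-flat. The function $\rho_\delta$ is
$1$-Lipschitz. The next lemma collects known results.

\begin{lemma}\label{l:CN}
For all $x\in M$ and $r>0$ we have
$\vol\big(B_1(x)\cap\{\rho_\delta<r\}\big)\le C_\delta\,r$.
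\end{lemma}

\begin{proof}
Let $\eta,r\in(0,1)$. We use the quantitative stratification theorem
\cite[Theorem 1.3]{CN13}, together with the absence of singularities of
codimension one \cite{CC97}. They give a set of volume at most $C_\eta r$ outside
of which every $y\in B_1(x)$ has the following property: for some
$\varrho\in[r,1]$, the ball $B_\varrho(y)$ is $\eta\varrho$-close to a Euclidean
ball of radius $\varrho$ in the Gromov--Hausdorff sense.

Take such a point $y$ and let $y'\in B_{\varrho/2}(y)$. Below, $o(1)$ refers to
$\eta\to0$. By volume convergence \cite{Co}, the volume of
$B_{\sqrt\eta\varrho}(y')$ is at least $1-o(1)$ times the Euclidean one. By
Bishop--Gromov, the same is true for all smaller concentric balls. By the almost
rigidity of this inequality \cite{CC96}, all these balls are $o(1)$-close to
Euclidean balls, relative to their radius. The existence theorem for harmonic
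splitting maps, see \cite{CC96} and \cite[Lemma 1.21]{CN15}, now shows that
$B_{r'}(y')$ is $\delta$-flat for all $r'\le\eta\varrho$, provided that $\eta$ is
small in terms of $n$ and $\delta$. Thus $\rho_\delta(y)\ge\eta r$, and the lemma
follows.
\end{proof}

On a $\delta$-flat ball, $d\theta$ is close in $L^2$ to a bounded form. The point
of the next lemma is that the bound does not depend on $\delta$.

\begin{lemma}\label{l:approx}
There is $C_1=C_1(n,v)\ge1$ with the following property. Suppose that
$\Lambda r\le1$, that $B_r(x)$ is $\delta$-flat, and that
\[
\|d\theta\|_{2,B_{\Lambda r}(x)}+\delta^{-1}r\sup_{B_r(x)}|d^*d\theta|\le m .
\]
Then $\|(|d\theta|-C_1m)_+\|_{2,B_{r/4}(x)}\le C_1\sqrt\delta\,m$.
\end{lemma}

\begin{proof}
Rescale to $r=1$ and normalize $m=1$. All balls are centered at $x$. Let $X$ be
the Coulomb gauge on $B_1$. Then $|\Box X|\le\delta$. By Lemma~\ref{l:poincare}
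and \eqref{e:coulomb}, $|X|\le C$ on $B_{3/4}$.

Put $\xi_i=\langle X,db_i\rangle$. Since $b_i$ is harmonic, the Bochner formula
gives
\begin{align*}
\Delta\xi_i&=2\langle\nabla X,\Hess b_i\rangle+2\Ric(X,\nabla b_i)-\langle\Box X,db_i\rangle\\
&=2\Div\big(\Hess b_i(X,\cdot)\big)-\langle\Box X,db_i\rangle .
\end{align*}
Note that the Ricci tensor, for which we have no upper bound, has disappeared. Let
$\tilde\xi_i$ be the harmonic function on $B_{3/4}$ with
$\xi_i-\tilde\xi_i\in W^{1,2}_0(B_{3/4})$. The ball $B_1$ carries a non-constant
harmonic function, so $B_1\ne M$ and $B_1\setminus B_{3/4}$ contains a ball of
radius $1/8$. Hence the Poincar\'e inequality holds in $W_0^{1,2}(B_{3/4})$ with a
uniform constant. Testing the equation with $\xi_i-\tilde\xi_i$, we get
\[
\|\xi_i-\tilde\xi_i\|_{L^2(B_{3/4})}\le C\delta .
\]
By the maximum principle $|\tilde\xi_i|\le C$. The Cheng--Yau estimate and the
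Bochner formula then give $|d\tilde\xi_i|\le C$ on $B_{1/2}$ and
$\|\Hess\tilde\xi_i\|_{L^2(B_{1/2})}\le C$.

Let $\tilde X=\sum_i\tilde\xi_i\,db_i$ and $Z=X-\tilde X$. The endomorphism
$\sum_idb_i\otimes db_i$ has the same eigenvalues as the matrix
$(\langle\nabla b_i,\nabla b_j\rangle)$. Therefore
$\|X-\sum_i\xi_i\,db_i\|_{L^2(B_{3/4})}\le C\delta$. Since
$d\tilde X=\sum_id\tilde\xi_i\wedge db_i$, on $B_{1/2}$ we have
\[
|d\tilde X|\le C,\qquad\|Z\|_{L^2}\le C\delta,\qquad
\|dZ\|_{L^2}+\|d^*dZ\|_{L^2}\le C .
\]
It follows that
\[
\int_{B_{1/4}}|d\theta-d\tilde X|^2\le\int\chi_x|dZ|^2
=\int\langle Z,d^*(\chi_x\,dZ)\rangle\le C\delta ,
\]
which proves the lemma.
\end{proof}

The last tool is a real-variable lemma that goes back to \cite{CP,Sh}. We include
a proof in our setting, using the exit time argument of \cite{AM}. If $B=B_r(y)$,
we write $\Gamma B=B_{\Gamma r}(y)$.

\begin{lemma}\label{l:shen}
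Let $2<p<q<\infty$ and $a,\Gamma\ge1$. There are $\eta\in(0,1)$ and $C$, depending
only on $n,v,p,q,a,\Gamma$, with the following property. Let $R\le1/2$, let
$F\ge0$ be continuous on $M$, and let $0\le\Phi\in L^p(B_{2R}(x))$. Suppose that on
each ball $B=B_r(y)$ with $d(x,y)+\Gamma r\le2R$ one has $F\le F_1+F_2$, where
$F_1,F_2\ge0$ and
\[
\|F_1\|_{2,B}\le\eta\|F\|_{2,\Gamma B}+a\|\Phi\|_{2,\Gamma B},\qquad
\|F_2\|_{q,B}\le a\big(\|F\|_{2,\Gamma B}+\|\Phi\|_{2,\Gamma B}\big).
\]
Then $\|F\|_{p,B_R(x)}\le C\big(\|F\|_{2,B_{2R}(x)}+\|\Phi\|_{p,B_{2R}(x)}\big)$.
\end{lemma}

\begin{proof}
Put $U=F^2+(a/\eta)^2\Phi^2$. The assumptions imply
\[
\|F_1\|_{2,B}^2\le2\eta^2\fint_{\Gamma B}U,\qquad
\|F_2\|_{q,B}^2\le2a^2\fint_{\Gamma B}U .
\]
Let $R\le R_1<R_2\le2R$ and $\ell=R_2-R_1$. Set
$\lambda_0=C(R/\ell)^n\fint_{B_{2R}(x)}U$, with $C$ so large that
$\fint_{B_r(y)}U\le\lambda_0$ whenever $y\in B_{R_1}(x)$ and
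$\ell/(5\Gamma)\le r\le\ell$.

Let $\lambda>\lambda_0$. For each $y\in B_{R_1}(x)$ with $F(y)^2>\lambda$ there is
a largest $r\le\ell$ such that $\fint_{B_r(y)}U=\lambda$, and
$r<\ell/(5\Gamma)$. By Vitali's lemma we can select disjoint balls $B^i$ of this
kind such that the balls $5B^i$ cover $B_{R_1}(x)\cap\{F^2>\lambda\}$. They satisfy
\[
\fint_{5\Gamma B^i}U\le\lambda,\qquad
\lambda\vol B^i\le2\int_{B^i\cap\{U>\lambda/2\}}U .
\]
Let $T\ge1$, and use the decomposition of $F$ on $5B^i$. Where $F^2>T\lambda$ we
have $F^2\le4F_1^2+2^q(T\lambda)^{1-q/2}F_2^q$. Summing over $i$, we obtain
\[
\int_{B_{R_1}(x)\cap\{F^2>T\lambda\}}F^2
\le C\big(\eta^2+T^{1-q/2}\big)\int_{B_{R_2}(x)\cap\{U>\lambda/2\}}U ,
\]
with $C$ independent of $\eta$ and $T$. Multiply by $T^{p/2-1}\lambda^{p/2-2}$ and
integrate over $\lambda>\lambda_0$. This gives
\[
\int_{B_{R_1}(x)}F^p\le(T\lambda_0)^{p/2-1}\int_{B_{2R}(x)}F^2
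+C\big(\eta^2T^{p/2-1}+T^{(p-q)/2}\big)\int_{B_{R_2}(x)}U^{p/2}.
\]
Choosing $T$ large and then $\eta$ small, we arrive at
\[
\int_{B_{R_1}(x)}F^p\le\frac12\int_{B_{R_2}(x)}F^p
+C\Big(\frac R\ell\Big)^{np/2}R^n\big(\|F\|_{2,B_{2R}(x)}+\|\Phi\|_{p,B_{2R}(x)}\big)^p .
\]
We conclude by iterating along the radii $(2-\sigma^j)R$, $j\ge0$, where
$\sigma<1$ is such that $\sigma^{np/2}>1/2$.
\end{proof}

\section{Proofs of the results}\label{s:proofs}

In this section the constants may also depend on $p$.

\begin{proof}[Proof of Theorem~\ref{t:interior}]
After rescaling we may assume that $r=1/2$ and that \eqref{H} holds with $K=1$.
Normalize $G(x,1)=1$ and let $\varepsilon=1/(2p)$. By Proposition~\ref{p:morrey},
\begin{equation}\label{e:morrey}
G(y,\varrho)\le C\varrho^{-\varepsilon}\qquad\text{for }y\in B_{1/2}(x),\ \varrho\le1/2 .
\end{equation}
Let $\eta$ be given by Lemma~\ref{l:shen} for $q=2p$, $a=C_1$ and $\Gamma=4\Lambda$.
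Fix $\delta$ such that $C_1\sqrt\delta\le\eta$.

Let $y\in B_{1/2}(x)$ and $2R\le\min\{\rho_\delta(y),1/2\}$. We apply
Lemma~\ref{l:shen} on $B_{2R}(y)$ to $F=|d\theta|$ and to the constant function
$\Phi=2R\,\delta^{-1}\sup_{B_{2R}(y)}|d^*d\theta|$. If $B$ is one of the balls in
that lemma, then $4B$ is $\delta$-flat. By Lemma~\ref{l:approx}, the assumptions
hold with
\[
F_1=(F-C_1m)_+,\qquad F_2=C_1m,\qquad m=\|F\|_{2,\Gamma B}+\Phi .
\]
Together with \eqref{e:morrey}, this gives
\begin{equation}\label{e:whitney}
\|d\theta\|_{p,B_R(y)}\le C\,G(y,2R)\le CR^{-\varepsilon}.
\end{equation}

For $k\ge1$ let $\Omega_k=\{y\in B_{1/2}(x):2^{-k}<\rho_\delta(y)\le2^{1-k}\}$. By
Lemma~\ref{l:CN}, these sets cover almost all of $B_{1/2}(x)$. Put $R=2^{-k-1}$
and cover $\Omega_k$ with the balls $B_R(y_i)$, where $\{y_i\}$ is a maximal
$R$-separated subset of $\Omega_k$. The balls $B_{R/2}(y_i)$ are disjoint and lie
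in $B_1(x)\cap\{\rho_\delta<2^{2-k}\}$. Hence $\sum_i\vol B_R(y_i)\le C2^{-k}$ by
Lemma~\ref{l:CN}, and \eqref{e:whitney} yields
\[
\int_{\Omega_k}|d\theta|^p\le C\,2^{-k}\,2^{k\varepsilon p}=C\,2^{-k/2}.
\]
Summing over $k$ proves the theorem.
\end{proof}

The two estimates of Theorem~\ref{t:forms} are obtained in the same way, following
the scheme of \cite{Sh}. We isolate the common part.

\begin{lemma}\label{l:global}
Assume \eqref{H} with $K=1$. Let $2<p<\infty$, let $\theta$ be a smooth one-form
and let $0\le\Phi\in L^p(M)$. Suppose that for every ball $B$ of radius $r\le1/4$
we can write $\theta=\theta_1+\theta_2$ with smooth forms such that
\begin{equation}\label{e:split}
\|d\theta_1\|_{2,2B}+r\sup_{2B}\big(|\theta_2|+|d^*d\theta_2|\big)\le C\|\Phi\|_{2,4B}.
\end{equation}
Then $\|d\theta\|_{L^p}\le C\|\Phi\|_{L^p}$.
\end{lemma}

\begin{proof}
Theorem~\ref{t:interior} and \eqref{e:split} give
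$\|d\theta_2\|_{2p,B}\le C(\|d\theta\|_{2,4B}+\|\Phi\|_{2,4B})$. So
Lemma~\ref{l:shen} applies with $F_i=|d\theta_i|$ and $\Gamma=4$, and for every $x$
\[
\|d\theta\|_{p,B_{1/2}(x)}\le C\big(\|d\theta\|_{2,B_1(x)}+\|\Phi\|_{p,B_1(x)}\big).
\]
Next take $B=B_{1/4}(y)$. The identity
$\int\chi_y^2|d\theta_2|^2=\int\langle\theta_2,d^*(\chi_y^2\,d\theta_2)\rangle$,
Young's inequality and \eqref{e:split} give
$\|d\theta\|_{2,B}\le C\|\Phi\|_{2,4B}$. Covering $B_1(x)$ with at most $C$ such
balls, we find
\[
\int_{B_{1/2}(x)}|d\theta|^p\le C\int_{B_2(x)}\Phi^p .
\]
Finally we sum over a maximal $\frac12$-separated subset of $M$. The corresponding
balls of radius $2$ have bounded overlap.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:forms}]
If \eqref{H} holds with $K=0$, it holds with every $K>0$. So the case $K=0$ follows
from the case $K>0$ and Fatou's lemma. By scaling we may assume $K=1$. Write
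$\cL=\Box+2$. Both operators are contractions in $L^2$, and the one in
\eqref{e:proj} is symmetric. Hence it suffices to consider $p>2$. Given a ball $B$
of radius $r\le1/4$, let $0\le\chi\le1$ be smooth, supported in $4B$ and equal to
$1$ on $3B$.

\emph{Proof of \eqref{e:proj}.} Let $\theta=\cL^{-1}d^*\alpha$. This form is in
$L^p$, because $|\theta|\le\int_0^\infty e^{-t}P_t|d^*\alpha|\,dt$. We test the
equation $\nabla^*\nabla\theta+\Ric(\theta)+2\theta=d^*\alpha$ with
$\zeta_k^2|\theta|^{p-2}\theta$. For large $k$ this gives
\[
\int\zeta_k^2|\theta|^{p-2}\big(|\nabla\theta|^2+|\theta|^2\big)
\le C\int\zeta_k|\theta|^{p-2}|\nabla\theta|\big(|\alpha|+|\nabla\zeta_k||\theta|\big).
\]
By Young's inequality, as $k\to\infty$ we get
$\int|\theta|^p\le C\int|\theta|^{p-2}|\alpha|^2$. Thus the function
$\Phi=|\alpha|+|\theta|$ satisfies $\|\Phi\|_{L^p}\le C\|\alpha\|_{L^p}$.

Set $\theta_1=\cL^{-1}d^*(\chi\alpha)$ and $\theta_2=\theta-\theta_1$. Both forms
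are coclosed, because $d^*\cL^{-1}=(2-\Delta)^{-1}d^*$. From
$\|d\theta_1\|_{L^2}^2+2\|\theta_1\|_{L^2}^2=\int\langle\chi\alpha,d\theta_1\rangle$
we get
\[
\|d\theta_1\|_{L^2}+\|\theta_1\|_{L^2}\le2\|\alpha\|_{L^2(4B)} .
\]
On $3B$ we have $\cL\theta_2=0$. So $d^*d\theta_2=-2\theta_2$ there, and
$|\theta_2|^2$ is subharmonic. By the mean value inequality,
\[
\sup_{2B}\big(|\theta_2|+|d^*d\theta_2|\big)\le C\|\theta-\theta_1\|_{2,3B}\le C\|\Phi\|_{2,4B}.
\]
This proves \eqref{e:split}, and Lemma~\ref{l:global} gives \eqref{e:proj}.

\emph{Proof of \eqref{e:riesz}.} Let $\theta=\cL^{-1/2}\beta$ and
$\Phi=\sup_{t>0}(P_t|\beta|^2)^{1/2}\ge|\beta|$. Stein's maximal theorem
\cite{St}, applied in $L^{p/2}$, gives $\|\Phi\|_{L^p}\le C\|\beta\|_{L^p}$. Set
\[
\gamma=(1-\chi)\beta,\qquad\theta_1=\cL^{-1/2}(\chi\beta),\qquad\theta_2=\cL^{-1/2}\gamma .
\]
Then $\|d\theta_1\|_{L^2}\le\|\beta\|_{L^2(4B)}$. To estimate $\theta_2$, we use
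$d^*d\theta_2=\cL\theta_2-2\theta_2-dd^*\theta_2$ and the formulas
\begin{gather*}
\theta_2=\frac1{\sqrt\pi}\int_0^\infty e^{-t\cL}\gamma\,\frac{dt}{t^{1/2}},\qquad
\cL\theta_2=\frac1{2\sqrt\pi}\int_0^\infty(\gamma-e^{-t\cL}\gamma)\frac{dt}{t^{3/2}},\\
dd^*\theta_2=\frac1{\sqrt\pi}\int_0^\infty e^{-2t}\,dP_td^*\gamma\,\frac{dt}{t^{1/2}} .
\end{gather*}
We have $|e^{-t\cL}\gamma|\le e^{-t}(P_t|\gamma|^2)^{1/2}$. Let
$\sigma=\min\{t/2,1\}$. Integration by parts, the Cauchy--Schwarz inequality and
\eqref{e:fisher} give $|P_\sigma d^*\gamma|^2\le C\sigma^{-1}P_\sigma|\gamma|^2$.
By \eqref{e:BL} and Jensen's inequality,
\[
|dP_td^*\gamma|^2\le C\sigma^{-1}P_{t-\sigma}\big(|P_\sigma d^*\gamma|^2\big)
\le C\sigma^{-2}P_t|\gamma|^2 .
\]
Since $\gamma=0$ on $3B$, we conclude that on $2B$
\begin{equation}\label{e:far}
|\theta_2|+|d^*d\theta_2|\le C\int_0^\infty\big(P_t|\gamma|^2\big)^{1/2}\frac{dt}{t^{3/2}} .
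\end{equation}
Let $z\in2B$ and $z'\in4B$. By \eqref{e:gauss},
\begin{align*}
H_t(z,y)&\le C(t/r^2)^2H_{2r^2}(z',y)&&\text{for }t\le r^2\text{ and }y\notin3B,\\
H_{r^2}(z,y)&\le CH_{2r^2}(z',y)&&\text{for all }y .
\end{align*}
The second bound implies $P_t|\gamma|^2(z)\le CP_{t+r^2}|\gamma|^2(z')$ for
$t\ge r^2$. Hence
\[
\big(P_t|\gamma|^2(z)\big)^{1/2}\le C\min\{1,t/r^2\}\,\Phi(z')\qquad\text{for all }t>0 ,
\]
and the right-hand side of \eqref{e:far} is at most $Cr^{-1}\inf_{4B}\Phi$. This
proves \eqref{e:split}, and Lemma~\ref{l:global} gives \eqref{e:riesz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:kahler}]
Let $\omega=g(J\cdot,\cdot)$ be the K\"ahler form. Since $\omega$ is parallel,
\begin{equation}\label{e:kahler}
d^*(\varphi\,\omega)=-d^c\varphi,\qquad\Box(\varphi\,\omega)=-(\Delta\varphi)\,\omega .
\end{equation}
The operators $\Box$ and $d^*$ commute. So for $K>0$
\[
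dd^c\varphi=d(\Box+2K^2)^{-1}d^*\big((\Delta\varphi-2K^2\varphi)\,\omega\big),
\]
and the estimate follows from \eqref{e:proj}. If \eqref{H} holds with $K=0$, we
apply this for every $K>0$ and let $K\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:hk}]
Let $J_1,J_2,J_3=J_1J_2$ be the parallel complex structures. On symmetric bilinear
forms consider the maps $\iota_ah=h(J_a\cdot,J_a\cdot)$. They are commuting
orthogonal involutions, and $\iota_1\iota_2\iota_3$ is the identity. So on each
joint eigenspace at least one of them acts as $+1$, and
\[
4|h|^2\le\sum_{a=1}^3|h+\iota_ah|^2 .
\]
For $h=\Hess\varphi$ we have $h+\iota_ah=dd^c_{J_a}\varphi(\cdot,J_a\cdot)$. It
remains to apply Theorem~\ref{t:kahler} to each of the three complex structures.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sob}]
The Laplacian is the trace of $dd^c$, which gives one inclusion. For the other
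one, recall that $C_c^\infty(M)$ is dense in $H^{2,p}(M)$ on every complete
manifold, by a theorem of O.~Milatovic \cite[Appendix A]{GPM}. Hence
Theorem~\ref{t:kahler} extends to $H^{2,p}(M)$. So does the gradient estimate
$\|\nabla\varphi\|_{L^p}\le C(\|\varphi\|_{L^p}+\|\Delta\varphi\|_{L^p})$, which
holds under a lower Ricci bound \cite{CTT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:liouville}]
Here \eqref{H} holds with $K=0$. Testing $\Box\theta=0$ with a cut-off of $\theta$
gives, for large $R$,
\[
\|d\theta\|_{2,B_R}+\|d^*\theta\|_{2,B_R}=O(R^{\gamma-1}).
\]
The function $d^*\theta$ is harmonic, so it vanishes by the mean value inequality.
Thus $d^*d\theta=0$, and Theorem~\ref{t:interior} gives
$\|d\theta\|_{L^p(B_R)}=O(R^{n/p+\gamma-1})$. Taking $p$ large and letting
$R\to\infty$, we get $d\theta=0$. Step 1 of Lemma~\ref{l:cech} now applies at every
scale, so $\theta$ is exact.

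If $M$ is K\"ahler and $u=O(r^{1+\gamma})$ is harmonic, then $\Box d^cu=0$ by
\eqref{e:kahler}, and $|d^cu|=O(r^\gamma)$ by the Cheng--Yau estimate. Hence
$d^cu=dw$ for some function $w$, and $u+iw$ is holomorphic.
\end{proof}

We end with the two examples announced in the Introduction.

\begin{remark}\label{r:v}
For each $p>2$, the constant in Theorem~\ref{t:kahler} must depend on $v$, even for
Ricci-flat metrics. The example is a variant of the Taub--NUT example used in
\cite{CH,Ch}. Let $a_1,\dots,a_N$ be the $N=m^3$ points of
$(m^{-1}\mathbb Z)^3\cap[0,1)^3$, and let $V=\sum_i(2|x-a_i|)^{-1}$ on $\R^3$. The
Gibbons--Hawking metric $V\,dx^2+V^{-1}\Theta^2$, where $d\Theta=*dV$, is complete
and hyperk\"ahler, and it has Euclidean volume growth \cite{GH}. Its volume
projects to $2\pi V\,dx$, one has $\Delta=V^{-1}\Delta_{\R^3}$ on functions of $x$,
and $d^cx_1=\pm V^{-1}\Theta$ for one of the complex structures.

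Take $\varphi=\chi(x)\,x_1$, where $\chi\in C_c^\infty(\R^3)$ equals $1$ for
$|x|\le3$. On the support of $\Delta\varphi$ the function $V$ is comparable to $N$,
so $\|\Delta\varphi\|_{L^p}^p\le CN^{1-p}$. Where $|x-a_i|\le c/N$, the function
$V-(2|x-a_i|)^{-1}$ and its Euclidean gradient are $O(N)$. For small $c$ this gives
$|dd^c\varphi|\ge V^{-2}|\nabla_{\R^3}V|\ge1$ there. Each of these $N$ regions has
volume at least $c'N^{-2}$. Therefore
$\|dd^c\varphi\|_{L^p}^p\ge c''N^{p-2}\|\Delta\varphi\|_{L^p}^p$, with $c''$
independent of $N$.
\end{remark}

\begin{remark}\label{r:degree}
The Eguchi--Hanson space $\mathcal E$ carries a non-zero closed and coclosed
two-form $\alpha$ with $|\alpha|=O(r^{-4})$. The product $\R\times\mathcal E$
satisfies \eqref{H} with $K=0$. If $t$ is the coordinate on $\R$, the two-form
$\theta=t\alpha$ satisfies $d^*d\theta=0$, and $\|d\theta\|_{p,B_R}$ is comparable
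to $R^{-4/p}$ for $p\ge2$ and large $R$. Hence the analogue of
Theorem~\ref{t:interior} for two-forms fails for every $p>2$.
\end{remark}

\end{document}
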